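\documentclass{amsart}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremX}{Theorem}
\renewcommand{\thetheoremX}{\Alph{theoremX}}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ep}{end}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\op}{\mathfrak{D}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\relHor}{\mathcal{R}^{\mathrm{Hor}}}

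\begin{document}
\title{The $h$-Principle for Horizontal Immersions in Generic Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58A30, 57R42, 58A20, 58C15}
\keywords{Horizontal immersions, Generic distributions, Quaternionic contact structures, Corrugations, Nash--Gromov implicit function theorem, h-principle}

\begin{abstract}
Gromov conjectured that regular horizontal immersions of a $k$-manifold into a distribution of rank $n$ and corank $p$ satisfy the $h$-principle as soon as the horizontality equation is underdetermined, that is, $n>k(p+1)$. We prove this for generic distributions, in all dimensions and coranks, in the parametric, relative and $C^0$-dense form. We also show that without genericity the conjecture fails in every such dimension when $p\ge2$. The proof rests on a pointwise criterion for flexibility, which also gives the $h$-principle for quaternionic contact structures with no restriction on the dimension.
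\end{abstract}

\maketitle

\section{Introduction}
Let $\D\subset TM$ be a distribution of rank $n$ and corank $p$. An immersion $u:\Sigma\to M$ is called \emph{horizontal} if $du$ takes its values in $\D$. A bracket-generating distribution has enough horizontal curves to join any two nearby points. Horizontal immersions of higher dimension are much scarcer, and one wants to know for which $k=\dim\Sigma$ their existence and classification reduce to homotopy theory.

The general theory is due to Gromov \cite{Gro86,Gro96}. The tangent spaces of a horizontal immersion are isotropic for the curvature form $\Omega$ of $\D$. If they are also \emph{$\Omega$-regular}, the linearized equation can be solved algebraically and Nash's implicit function theorem applies. Regular isotropic $k$-planes exist only if $n\ge k(p+1)$. In this range Gromov proved the $h$-principle for \emph{open} manifolds, and approximated continuous maps into generic distributions, locally in the target, by horizontal immersions of \emph{branched} manifolds (see \cite{Pan}). For closed manifolds he needed the immersions to be \emph{overregular}: each tangent space has to lie in a regular isotropic $(k+1)$-plane. This forces $n\ge(k+1)(p+1)$. He conjectured that regularity alone suffices whenever
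\[ n>k(p+1), \]
which says that there are more unknowns than equations, once reparametrizations are discounted. We refer to \cite[\S4.2]{Gro96}, and to the introduction of \cite{BD} for this formulation.

Overregularity has been removed for several special classes. The contact case is classical \cite{Duc,Gro86}. Bhowmick and Datta \cite{BD} treated corank-$2$ fat distributions of degree $2$, and quaternionic contact structures of rank at least $4k+4$. These proofs extend the immersion to a domain of higher dimension, using the special algebra of $\Omega$. For curves, under weaker notions of regularity, there are $h$-principles of del Pino and Presas \cite{PP} and of Mart\'inez-Aguinaga and del Pino \cite{MP22}.\medskip

In this article we prove the conjecture for generic distributions and disprove it for arbitrary ones. By the \emph{complete} $h$-principle we mean the parametric, relative and $C^0$-dense one (Definition \ref{defn:complete}).

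\begin{theoremX}[Theorem \ref{thm:generic}]\label{thmA}
Let $n>k(p+1)$ and let $M$ be a manifold of dimension $n+p$. For every $\D$ in a residual set of rank $n$ distributions on $M$, and every $k$-manifold $\Sigma$, the $\Omega$-regular horizontal immersions $\Sigma\to(M,\D)$ satisfy the complete $h$-principle.
\end{theoremX}

Genericity can also be imposed pointwise. In this form the result covers generic Carnot groups of step $2$.

\begin{theoremX}[Theorem \ref{thm:generic}, Corollary \ref{corr:existence}]\label{thmB}
Let $n>k(p+1)$. There is a nonempty Zariski open set $\A_0\subset\hom(\Lambda^2\R^n,\R^p)$, invariant under changes of basis, such that the complete $h$-principle holds for every distribution whose curvature lies in $\A_0$ at each point. For such a distribution, every closed parallelizable $k$-manifold embeds horizontally in every nonempty open subset of $M$.
\end{theoremX}

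Genericity cannot be dropped, and Theorem \ref{thmB} does not extend to $n=k(p+1)$.

\begin{theoremX}[Theorem \ref{thm:counter}]\label{thmC}
For every $k\ge1$, $p\ge2$ and $n\ge k(p+1)$ there is a step-$2$ Carnot group of rank $n$ and corank $p$ in which the $h$-principle fails for $\Omega$-regular horizontal immersions of the $k$-torus. For $p=2$ and $n=3k$ it fails in the generic such group.
\end{theoremX}

The method also applies to fat distributions. In particular, it settles the critical dimension $\rk\D=4\dim\Sigma$ for quaternionic contact structures, which is not covered by \cite{BD}.

\begin{theoremX}[Theorem \ref{thm:fat}]\label{thmD}
Horizontal immersions of an arbitrary manifold into a quaternionic contact structure satisfy the complete $h$-principle. So do $\Omega$-regular horizontal immersions of $k$-manifolds into a fat distribution of any corank $p$ and rank $n>(2k-1)p$.
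\end{theoremX}

Our proof does not enlarge the domain. We first construct corrugations that solve the horizontality equation exactly, by applying Nash's theorem with the fast variables treated as independent ones. As in Gromov's convex integration, they can be used along a $(k-1)$-plane $W$ satisfying an ampleness condition. The main difficulty is that non-ample planes can occur in codimension $3$, however large $k$ is, so general position does not remove them. Nor can they be ignored: for functions without critical points, ampleness fails only in codimension $k-1$, and there is no $h$-principle. We show that a second, small corrugation steers around the non-ample planes, except for a subset of codimension greater than $k$. That subset can be circumvented with any number of parameters.

Several ingredients have antecedents. Our corrugations have the form used for open relations by Theilli\`ere \cite{The}. Avoiding non-ample directions is the theme of \cite{MP21}, again for open relations and by a different mechanism. The reduction of flexibility to moving a hypersurface backwards is related to Gromov's compressibility \cite[\S2.2.3]{Gro86}, to the wrinkles of \cite{EM}, to the saucers of \cite{BEM}, and to the group-like sheaves of \cite{Kup}.

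Section \ref{sec:prelim} collects what we need from the theory of the $h$-principle. In Section \ref{sec:criterion} we prove a criterion valid for arbitrary distributions. Section \ref{sec:algebra} studies the non-ample planes of a generic curvature form, and the main theorems are deduced in Section \ref{sec:main}.

\section{Preliminaries of $h$-Principle}\label{sec:prelim}
Let $k,p\ge1$, let $\lambda:TM\to TM/\D$ be the quotient map, and let $\Omega(X,Y)=-\lambda([X,Y])$ be the curvature form of $\D$. A \emph{chart} of $M$ will always come with trivializations of $\D$ and $TM/\D$. There $\lambda$ is an $\R^p$-valued $1$-form on an open subset of $\R^{n+p}$, and $\Omega=d\lambda|_\D$.

\begin{defn}
A linear map $F:\R^j\to\D_m$ is \emph{isotropic} if $F^*\Omega=0$. It is \emph{$\Omega$-regular}, or \emph{regular}, if $\xi\mapsto\Omega(\xi,F\,\cdot)$ maps $\D_m$ onto $\hom(\R^j,T_mM/\D_m)$. Regular maps are injective, and we use the same words for subspaces.
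\end{defn}

Let $\J$ be the space of regular isotropic maps $\R^k\to\D_m$, $m\in M$, and let $\relHor\subset J^1(\Sigma,M)$ be the corresponding relation. Regularity makes the isotropy equations independent, so $\J$ is a manifold which submerses to $M$. A \emph{solution} is a regular horizontal immersion of a $k$-manifold. A \emph{family} of smooth maps depends continuously, in the $C^\infty$-topology, on a parameter $s$ in a compact space $P$. We usually omit $s$ from the notation.

\begin{defn}\label{defn:complete}
The relation $\relHor$ satisfies the \emph{complete $h$-principle} if the following holds. Take a family of sections parametrized by a disc $P$, holonomic for $s\in\partial P$ and near a closed subpolyhedron $A\subset\Sigma$. Then it is homotopic to a holonomic family, relative to $\partial P$ and to a neighborhood of $A$, by a homotopy which is arbitrarily $C^0$-small on the base maps.
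\end{defn}

\subsection{Sheaf Technique}
Let $\Phi$ be the sheaf of solutions on $\Sigma$. It is \emph{flexible} if for all compact $A\subset B$ the restriction of germs $\Phi(B)\to\Phi(A)$ is a Serre fibration.

\begin{theorem}[Gromov]\label{thm:sheaf}
If $\Phi$ is flexible for every open subset of $M$ as target, then $\relHor$ satisfies the complete $h$-principle.
\end{theorem}
\begin{proof}
The map $j^1$ from $\Phi$ to the flexible sheaf of sections of $\relHor$ is a local weak homotopy equivalence (\cite[\S2.3.2]{Gro86}, \cite[\S3.1]{BD}). By the sheaf homomorphism theorem \cite[pg.~77]{Gro86} it is a weak homotopy equivalence. As restrictions are fibrations, it is also one over any simplex relative to the boundary. Triangulate $\Sigma$ and $P$ finely, and assign to each top-dimensional product cell a small open set containing its image in $M$. Then argue by induction over the cells, using as target for each cell the intersection of the sets assigned to the top cells containing it.
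\end{proof}

\subsection{Analytic Technique}
We use the Nash--Gromov theorem together with its locality property.

\begin{theorem}[{\cite[\S2.3.2]{Gro86}}]\label{thm:nash}
Let $\op$ be a smooth differential operator on a Riemannian manifold $Q$, infinitesimally invertible over the set $\mathcal S$ of solutions of an open relation, and let $r>0$. On a fine $C^\infty$-neighborhood of $\mathcal S\times\{0\}$ there is a continuous map $(\xi,g)\mapsto\op_\xi^{-1}(g)\in\mathcal S$ with
\[\op(\op_\xi^{-1}(g))=\op(\xi)+g,\qquad \op_\xi^{-1}(0)=\xi.\]
The value of $\op_\xi^{-1}(g)$ at a point depends only on $\xi$ and $g$ over the $r$-ball about that point.
\end{theorem}

All our operators will be \emph{Pfaffian}, by which we mean that they have the form
\[\op_\bb(\xi)_i=\Lambda(\xi,\bb)\,X_i\xi+R_i(\xi,\bb)\in\R^p,\qquad i=1,\dots,k.\]
Here $\xi$ is an unknown and $\bb$ an auxiliary vector-valued function on $Q$. The matrix $\Lambda$ and the vectors $R_i$ are smooth functions of their values. Each $X_i$ is a combination of fixed vector fields with coefficients among the components of $\bb$. The linearization in $\xi$ can be written as $\dot\xi\mapsto X_i(\Lambda\dot\xi)+L_i\dot\xi$, where $L_i$ has order zero. We call $\op_\bb$ \emph{regular} at $\xi$ if $(\Lambda,L_1,\dots,L_k)$ is pointwise onto. For example, by Cartan's formula $u\mapsto(\lambda(\partial_iu))_i$ is regular at every solution.

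\begin{lemma}[Correction]\label{lemma:correction}
Let $(\xi,\bb,g)$ be a family depending on $(s,\eps)\in P\times[0,1]$. Suppose that $\op_\bb$ is regular at $\xi$ for $\eps=0$, and that $g$ vanishes for $\eps=0$ and outside a compact subset of $Q\times P$. Given $r>0$, for small $\eps$ there is a family $\xi'$ with $\op_\bb(\xi')=\op_\bb(\xi)+g$. Its value at a point depends only on $(\xi,\bb,g)$ over the $r$-ball, and equals that of $\xi$ if $g$ vanishes on this ball.
\end{lemma}
\begin{proof}
The operator $(\xi,\bb)\mapsto(\op_\bb(\xi),\bb)$ is infinitesimally invertible over the regular pairs: its linearization is triangular, and the part in $\xi$ is inverted by solving $\Lambda\dot\xi=0$, $L_i\dot\xi=g_i$. We apply Theorem \ref{thm:nash} to it, with right-hand side $(g,0)$.

Let $C\subset Q$ be a compact set containing the supports of $g$, and take $r$ small. For $(s,\eps)$ near $(s_0,0)$, modify $(\xi,\bb)$ away from the $3r$-neighborhood of $C$ so that it is independent of the parameters outside a compact set. The theorem then applies. By locality, the resulting difference $\xi'-\xi$ is supported within distance $r$ of $C$ and does not depend on the modification. Compactness of $P$ finishes the proof.
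\end{proof}

Let $H$ be a $(k-1)$-manifold and $I$ an open interval, and write $x=(y,z)\in H\times I$. A homotopy $v_t$ of families of solutions on $H\times I$ is \emph{supported in} a compact set $K\subset H\times P$ if it is independent of $t$ at the points with $(y,s)\notin K$. The next lemma is a form of microflexibility.

\begin{lemma}[Interpolation]\label{lemma:interpolation}
Let $v_t$ be supported in $K$, let $K'$ be a neighborhood of $K$, and let $a<b$ in $I$. For small $\eps$ there is a family of solutions which equals $v_0$ near $\{z\le a\}$, equals $v_\eps$ near $\{z\ge b\}$, and equals $v_0$ outside $K'\times I$ and for those $s$ for which $v_\eps=v_0$. The same holds with $v_0$ and $v_\eps$ exchanged.
\end{lemma}
\begin{proof}
Interpolate along short geodesics of $M$, using a cut-off function of $z$. For the resulting maps $u$, the error $u^*\lambda$ is supported in a fixed compact subset of $K\times(a,b)$ and vanishes for $\eps=0$. Cover this set by finitely many products of coordinate domains and parameter sets, each mapped by $v_0$ into a chart. In each in turn apply Lemma \ref{lemma:correction} with $g=-\rho\,u^*\lambda$, where $\rho$ is a cut-off function. This removes the error where $\rho=1$, and creates none where there was none.
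\end{proof}

\section{A Criterion for the $h$-Principle of Regular Horizontal Immersions}\label{sec:criterion}
In this section $\D$ is an arbitrary distribution. For $F=(F_1,\dots,F_k)\in\J$ put $W(F)=\langle F_1,\dots,F_{k-1}\rangle$. These subspaces form a manifold $\G$, which is open in the space of regular isotropic $(k-1)$-planes and submerses to $M$. For a subspace $V\subset\D_m$ let $V^\Omega=\{\xi\in\D_m\mid\Omega(\xi,V)=0\}$.

Let $W\in\G$. We call $v\in W^\Omega$ a \emph{regular vector} if $W+\R v$ is a regular $k$-plane, or equivalently if $\Omega(\cdot,v):W^\Omega\to T_mM/\D_m$ is onto.

\begin{defn}
The plane $W$ is \emph{ample} if each connected component of the set of regular vectors has convex hull $W^\Omega$.
\end{defn}

This holds if the non-regular vectors have codimension at least $2$. Next, for $0\ne\eta\in W^*$ and $b\in(\ker\eta)^\Omega$, let $\eta\otimes b\in T_W\G$ be the velocity of the curve $\ker\eta+\R(w+tb)$, where $w\in W$ and $\eta(w)=1$. For fixed $\eta$ these vectors form a subspace $\Pi_\eta\subset T_W\G$.

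\begin{defn}\label{defn:negligible}
A closed set $Y\subset\G$ is \emph{thin} at $W\in Y$ if there is a smooth $\R^2$-valued function $\varphi$ near $W$, vanishing on $Y$, such that $d\varphi(\Pi_\eta)=\R^2$ for some $\eta$. It is \emph{negligible} if there are closed sets $Y=Y_0\supset Y_1\supset\dots\supset Y_l=\emptyset$ such that for each $W\in Y_j\setminus Y_{j+1}$ one of the following holds:
\begin{enumerate}
\item $Y_j$ is thin at $W$;
\item near $W$, the set $Y_j$ is a submanifold of $\G$ of codimension greater than $k$.
\end{enumerate}
\end{defn}

\begin{theorem}\label{thm:criterion}
If every $W\in\G$ outside a negligible set is ample, then $\relHor$ satisfies the complete $h$-principle over every $k$-manifold.
\end{theorem}

The proof occupies the rest of this section.

\subsection{Horizontal Corrugations}
We work in a chart of $M$. Let $T$ be the quotient of $\R^k$ by a lattice, with coordinates $\theta$.

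\begin{defn}
Let $F:\R^k\to\D_m$ be isotropic, but not necessarily regular or injective. A \emph{profile} for $F$ is a smooth map $(e,h):T\to\D_m\times\R^p$ such that $F+de$ is everywhere regular and
\begin{equation}\label{eqn:profile}
dh+\Omega\big(e,F+\tfrac12de\big)=0.
\end{equation}
\end{defn}

Differentiating \eqref{eqn:profile} shows that $F+de$ is isotropic, so it takes values in $\J$.

\begin{lemma}[Corrugation]\label{lemma:corrugation}
Let $f$ be a family of horizontal maps from an open set $X\subset\R^k$ to a chart. Let $(e,h)$ be a family of smooth maps on $X\times T$, vanishing outside a compact subset of $X\times P$, such that $(e,h)(x,\cdot)$ is a profile for $df_x$ for each $x$. Given $r>0$, for small $\eps>0$ there is a family of solutions $w$ on $X$ with the following properties.
\begin{enumerate}
\item $w(x)-f(x)$ and $dw_x-df_x-d_\theta e(x,x/\eps)$ tend to $0$ uniformly as $\eps\to0$.
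\item $w(x)$ depends only on $f,e,h$ over the $r$-ball about $x$, and equals $f(x)$ if $(e,h)$ vanishes there.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E:X\to\hom(\R^n,\R^{n+p})$ be the frame of $\D$ along $f$. On $Q=X\times T$ take unknowns $(a,q):Q\to\R^n\times\R^{n+p}$, and put
\[\tilde w=f+\eps Ea+\eps^2q,\qquad X_i=\eps\,\partial_{x_i}+\partial_{\theta_i},\qquad \op(a,q)_i=\eps^{-2}\lambda_{\tilde w}(X_i\tilde w).\]
The fields $X_i$ span the tangent spaces of the graph $\theta=x/\eps$. Hence, if $\op(a,q)=0$, then $w(x)=\tilde w(x,x/\eps)$ is horizontal. Since $\lambda_f(\partial_{x_i}f)=0$ and $\lambda_fE=0$, we have
\[\op(a,q)_i=\frac{\lambda_{\tilde w}-\lambda_f}{\eps}\big(\partial_{x_i}f+E\,X_ia\big)+\lambda_{\tilde w}\big((\partial_{x_i}E)a+X_iq\big).\]
This is a Pfaffian operator, smooth up to $\eps=0$, with auxiliary functions $f$, $df$ and $\eps$.

Let $\nabla$ be the ordinary derivative in the chart, and choose $a$ with $Ea=e$. Differentiating $\lambda_fE=0$ gives $\lambda_f(\partial_{x_i}E)a=-(\nabla_{\partial_{x_i}f}\lambda)e$. So at $\eps=0$,
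\begin{align*}
\op(a,q)_i&=\Omega(e,\partial_{x_i}f)+(\nabla_e\lambda)\partial_{\theta_i}e+\partial_{\theta_i}(\lambda q)\\
&=\Omega\big(e,\partial_{x_i}f+\tfrac12\partial_{\theta_i}e\big)+\partial_{\theta_i}\big(\lambda q+\tfrac12(\nabla_e\lambda)e\big).
\end{align*}
Using a fixed right inverse of $\lambda$, choose $q$ with $\lambda q+\frac12(\nabla_e\lambda)e=h$. By \eqref{eqn:profile}, $\op(a,q)$ vanishes for $\eps=0$. It vanishes for all $\eps$ off the support of the profile.

By Cartan's formula, for $\eps>0$ the linearization of $\op$ is
\[X_i\big(\eps^{-2}\lambda_{\tilde w}\dot w\big)+d\lambda_{\tilde w}\big(\eps^{-1}\dot w,\eps^{-1}X_i\tilde w\big),\qquad \dot w=\eps E\dot a+\eps^2\dot q.\]
Letting $\eps\to0$, we find
\[\Lambda(\dot a,\dot q)=\lambda\dot q+(\nabla_e\lambda)E\dot a,\qquad L_i(\dot a,\dot q)=\Omega\big(E\dot a,\partial_{x_i}f+\partial_{\theta_i}e\big).\]
These maps are jointly onto because $df+d_\theta e$ is regular. Lemma \ref{lemma:correction}, with $g=-\op(a,q)$, now gives exact solutions converging to $(a,q)$ in $C^\infty$. This proves (1) and (2). The maps $w$ are regular by (1).
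\end{proof}

\subsection{Bridges and Flexibility}
From now on $P$ is a cube. A \emph{collar} is a family of solutions on $H\times I$, where $0\in I$. Neighborhoods are taken in $H\times P\times I$.

\begin{defn}
Let $u,u'$ be collars which agree outside $K\times I$, where $K\subset H\times P$ is compact. A \emph{bridge} from $u$ to $u'$ in a neighborhood $O$ of $K\times\{0\}$ is a family of solutions on $H\times(I\cap(-\infty,0])$ which equals $u$ outside $O$ and equals $u'$ near $\{z=0\}$. We write $u\prec_Ku'$ if there is a bridge in every such $O$.
\end{defn}

The relation $\prec_K$ depends only on the germs along $\{z=0\}$. It is transitive: insert a bridge from $u'$ to $u''$ in the region where the first bridge equals $u'$. Bridges across other levels $\{z=\mathrm{const}\}$ are defined in the same way.

Let $\chi\ge0$ be a compactly supported smooth function on $H\times P$ such that $-\chi$ takes values in $I$. We \emph{slide} $u$ backwards by setting
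\[S_\chi u(y,z)=u(y,z-\chi(y)).\]
Moving forwards is trivial, that is,
\begin{equation}\label{eqn:forward}
S_\chi u\prec_{\supp\chi}u.
\end{equation}
Indeed, if $\beta$ decreases from $1$ to $0$ in a short interval to the left of $0$, then $u(y,z-\beta(z)\chi(y))$ is a bridge. The whole difficulty lies in the reverse direction.

\begin{defn}\label{defn:passable}
An element of $\J$ is \emph{passable} if it has an open neighborhood $\U\subset\J$ with the following property. Whenever $H\subset\R^{k-1}$ is open and all differentials of the maps $S_{\tau\chi}u$, $0\le\tau\le1$, lie in $\U$, we have $u\prec_{\supp\chi}S_\chi u$.
\end{defn}

The passable elements form an open set.

\begin{lemma}[Localization]\label{lemma:local}
Let $v_t$, $0\le t\le1$, be a homotopy of collars supported in $K$. Suppose that all elements of $\J$ are passable, or that $H\subset\R^{k-1}$ and the differentials of all $v_t$ along $K\times\{0\}$ are passable. Then $v_0\prec_Kv_1$.
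\end{lemma}
\begin{proof}
It suffices to prove $v_0\prec_{K'}v_1$ for every small compact neighborhood $K'$ of $K$. Choose finitely many functions $\rho_i\ge0$ supported in $K'$, with $\sum\rho_i=1$ on a neighborhood $K''$ of $K$. We take $\rho_i$ supported in the interior of a product $H_i\times P_i$ of a coordinate domain and a subcube. By the Lebesgue number lemma, if these products and $I$ are small, then for each $i$ and $t$ the differentials of $v_t$ over $H_i\times P_i\times I$ lie, with a uniform margin, in a set $\U$ as in Definition \ref{defn:passable}.

Put $\chi=c\sum\rho_i$ for a small $c>0$. Sliding successively by $c\rho_1,c\rho_2,\dots$, we get $v_t\prec_{K'}S_\chi v_t$ for every $t$.

By Lemma \ref{lemma:interpolation}, with $t$ as an additional parameter, there is $\eps>0$ with the following property. For $0\le t'-t\le\eps$ there is a collar $g$ which equals $v_t$ near $\{z\le-c\}$ and outside $K''\times I$, and equals $v_{t'}$ near $\{z\ge0\}$. As $\chi=c$ on $K''$, the collars $S_\chi v_t$ and $S_\chi g$ have the same germ along $\{z=0\}$. So do $g$ and $v_{t'}$. Using \eqref{eqn:forward}, we have on the level of germs
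\[v_t\prec_{K'}S_\chi v_t=S_\chi g\prec_{K'}g=v_{t'}.\]
Finitely many such steps lead from $v_0$ to $v_1$.
\end{proof}

\begin{prop}\label{prop:flexible}
If all elements of $\J$ are passable, then $\Phi$ is flexible.
\end{prop}
\begin{proof}
Let $u$ be a family of solutions near $B$, and let $v_t$ be a homotopy near $A\subset B$ with $v_0=u$. In the domain of $v_t$ choose a compact neighborhood of $A$ with smooth boundary $H$. Take a tubular neighborhood $H\times(-2,2)$ disjoint from $A$, with $z$ increasing inwards.

We regard $(s,t)\in P\times[0,1]$ as the parameter. Put $\bar t=\max\{t-\eps,0\}$. For small $\eps$, Lemma \ref{lemma:interpolation} gives solutions $g_t$, with $g_0=u$, equal to $v_{\bar t}$ near $\{z\le0\}$ and to $v_t$ near $\{z\ge1\}$. The homotopy $\tau\mapsto v_{\tau\bar t}$ is supported in $H\times P\times[\eps,1]$. By Lemma \ref{lemma:local} there is a bridge from $u$ to $v_{\bar t}$ in $\{t>0,\ z>-1\}$. Now use $u$ on the outside, the bridge for $-2<z\le0$, the solution $g_t$ for $0\le z\le1$, and $v_t$ further inside. This is a lift of $v_t$ starting at $u$.
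\end{proof}

Passable elements are supplied by the next two propositions.

\begin{prop}\label{prop:ample}
If $W(F_0)$ is ample, then $F_0$ is passable.
\end{prop}

\begin{prop}\label{prop:avoid}
Let $Y\subset\G$ be closed, and suppose that every $F$ with $W(F)\notin Y$ is passable. Let $W(F_0)\in Y$. Then $F_0$ is passable in each of the following cases:
\begin{enumerate}
\item $Y$ is thin at $W(F_0)$;
\item near $W(F_0)$, the set $Y$ is a submanifold of codimension greater than $k$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $Y_j$ be as in Definition \ref{defn:negligible}. Every $F$ with $W(F)\notin Y_j$ is passable: for $j=0$ by Proposition \ref{prop:ample}, and inductively by Proposition \ref{prop:avoid}. Hence all of $\J$ is passable, and $\Phi$ is flexible. The hypothesis is inherited by open subsets of $M$, so Theorem \ref{thm:sheaf} applies.
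\end{proof}

In the proofs below, $\U$ lies over a chart of $M$. Once $\U$ has been chosen, $u$ and $\chi$ are as in Definition \ref{defn:passable}, $K=\supp\chi$, and $O$ is a given neighborhood of $K\times\{0\}$.

\subsection{Proof of Proposition \ref{prop:ample}}
For $F\in\J$ and $\kappa\in\R$ put $F^\kappa=(F_1,\dots,F_{k-1},\kappa F_k)$. We shall construct profiles for $F^\kappa$ which depend only on $\theta_k$.

Let $W=W(F)$ and $v=F_k$, and let $C$ be the component of $v$ in the set of regular vectors of $W^\Omega$. It is an open cone. Call a curve $\gamma:[0,l]\to W^\Omega$ with $\gamma(0)=0$ \emph{admissible} if $\gamma'$ is a contractible loop in $C$, equal to $v$ near both ends. Put
\[\ep(\gamma)=\Big(\gamma(l),\ \tfrac12\int_0^l\Omega(\gamma,\gamma')\Big)\in W^\Omega\times\R^p.\]
Concatenation of curves corresponds to the group law
\[(a,h)(a',h')=\big(a+a',h+h'+\tfrac12\Omega(a,a')\big).\]
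The dilation $\gamma\mapsto\mu\gamma(\cdot/\mu)$, $\mu>0$, corresponds to $(a,h)\mapsto(\mu a,\mu^2h)$.

The map $\ep$ is a submersion, even if $\gamma'$ is varied only in a given open subinterval. Indeed, the first component can be varied freely. A variation $\xi$ of $\gamma$ supported in the subinterval changes the second by $\int\Omega(\xi,\gamma')$, which is arbitrary since $\gamma'$ is regular.

If $l=1$ and $\ep(\gamma)=(\kappa v,0)$, then $e(\theta)=\gamma(\theta_k)-\kappa\theta_kv$ is smooth on $\R^k/\Z^k$. Integration by parts gives
\[\int_0^1\Omega\big(e,\kappa v+\tfrac12e'\big)=\tfrac12\int_0^1\Omega(\gamma,\gamma')=0.\]
Since also $\Omega(e,W)=0$, equation \eqref{eqn:profile} has a unique periodic solution $h$ with $h(0)=0$. Thus $\gamma$ defines a profile for $F^\kappa$.\smallskip

\noindent\underline{Step 1: A closed curve.} Let $F=F_0$, and let $\mathcal E$ be the set of values of $\ep$. It is an open semigroup, invariant under dilations. Its projection to $W^\Omega$ is an open convex cone. The closure of this cone contains $C$, because $\gamma'$ may run quickly to any point of $C$, stay there, and return the same way. By ampleness the projection is all of $W^\Omega$.

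Given $a,b\in W^\Omega$, choose $g_1,\dots,g_4\in\mathcal E$ lying over $a,b,-a,-b$. Then
\[g_1^jg_2^jg_3^jg_4^j=\big(0,\ j^2\Omega(a,b)+O(j)\big).\]
So the closure of the convex cone $\mathcal E\cap(0\times\R^p)$ contains all the vectors $\Omega(a,b)$. These form a symmetric spanning set, and the cone is therefore all of $\R^p$. Hence there is an admissible $\gamma_1$ on $[0,1]$ with $\ep(\gamma_1)=0$. Choose a smooth homotopy $\gamma_\alpha$ of admissible curves from $\gamma_0(t)=tv$ to $\gamma_1$.

For $F$ near $F_0$, identify the spaces $W(F)^\Omega$ smoothly so that $F_k$ corresponds to $v$. The velocities of the $\gamma_\alpha$ remain regular. By submersivity we can correct $\gamma_\alpha$, smoothly in $F$ and without changing $\gamma_0$, so that $\ep(\gamma_1)=0$ for all $F$ in a compact neighborhood of $F_0$. Let $\U$ be its interior.\smallskip

\noindent\underline{Step 2: The profiles.} We claim that for every $L>0$ there are profiles for $F^\kappa$, depending on $F\in\U$ and on
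\[(\kappa,\alpha)\in\big(\{1\}\times[0,1]\big)\cup\big([-L,1]\times\{1\}\big),\]
which are smooth over each of the two segments and vanish for $(\kappa,\alpha)=(1,0)$.

Dilate $\gamma_\alpha$ by a small factor $\mu$, and follow it by the straight segment of velocity $v$ and duration $1-\mu$. The value of $\ep$ tends to $(v,0)$ as $\mu\to0$, and equals $(v,0)$ for $\alpha=0$. By the ordinary implicit function theorem, a small change of the velocity in $(\frac12,1)$, trivial for $\alpha=0$, makes it exactly $(v,0)$.

The last curve of this homotopy begins with a dilate of $\gamma_1$. Increasing the dilation factor of that part does not change $\ep$. Continue the homotopy in this way, until the curve begins with a straight piece of velocity $v$ and duration greater than $L+1$. Reparametrized by $\alpha\in[0,1]$, this gives the curves over the first segment. Over the second, delete an initial piece of duration $1-\kappa$ and translate the curve back to the origin. Then $\ep=(\kappa v,0)$.

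Finally, reparametrize all curves on $[0,1]$ by diffeomorphisms which have derivative $1$ near the ends, depend smoothly on $l$, and are the identity for $l=1$. This proves the claim.\smallskip

\noindent\underline{Step 3: The bridge.} Take $c>0$ small, with $K\times[-c,0]\subset O$. Let $\beta$ increase from $0$ to $1$, with $\supp\beta'\subset(-c,0)$. The map $f(y,z)=u(y,z-\beta(z)\chi(y))$ is horizontal and has the boundary behavior required of a bridge from $u$ to $S_\chi u$. Its differential at $(y,z)$ is $F^\kappa$, where $\kappa=1-\beta'\chi$ and $F\in\U$ is the differential of $S_{\tau\chi}u$ for $\tau=\beta(z)$.

Choose $L$ with $\kappa\ge-L$. Let $\alpha$ be a cut-off function equal to $1$ near $K\times\supp\beta'$, with compact support in $O\cap\{-c<z<0\}$. Lemma \ref{lemma:corrugation}, applied to $f$ and the profiles of Step 2, gives the bridge.\qed

\subsection{Proof of Proposition \ref{prop:avoid} (1)}
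Let $\varphi$ and $\eta$ be as in Definition \ref{defn:negligible}. Choose $b_1,b_2\in(\ker\eta)^\Omega$ so that $d\varphi(\eta\otimes b_1)$, $d\varphi(\eta\otimes b_2)$ is the standard basis of $\R^2$. We shall make the tangent planes of one level $\{z=\mathrm{const}\}$ circle around $Y$.\smallskip

\noindent\underline{Step 1: A linear profile.} Using $F_0$, regard $\eta$ as a linear function of $\theta_1,\dots,\theta_{k-1}$. Let $T=\R^k/(\Gamma\times2\pi\Z)$, where $\Gamma\subset\R^{k-1}$ is a lattice with $\eta(\Gamma)=2\pi\Z$. For $b\in(\ker\eta)^\Omega$ we can write
\[\Omega(b,F_0\,\cdot)=\nu(b)\,\eta+\nu'(b)\,d\theta_k,\]
with linear $\R^p$-valued maps $\nu,\nu'$. Let $B(t)=-b_1\cos t-b_2\sin t$, and evaluate $B$ and its derivatives at $t=\eta(\theta)$. Identify the fibers of $\D$ over the chart. For $F$ near $F_0$, let $\sigma_F$ be a right inverse of $\xi\mapsto\Omega(\xi,F\,\cdot)$, smooth in $F$. Put
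\[h^0=-\nu(B)-\sin\theta_k\;\nu'(B'),\qquad e^0=B'-\sigma_F\big(dh^0+\Omega(B',F\,\cdot)\big).\]
Then $dh^0+\Omega(e^0,F\,\cdot)=0$. Moreover $e^0=B'$ when $F=F_0$ and $\theta_k=0$.\smallskip

\noindent\underline{Step 2: An exact profile.} Let $\U'$ be a small neighborhood of $F_0$, and let $\rho(F,\alpha)$ be a compactly supported function on $\U'\times\R$ equal to $\alpha$ near $\{F_0\}\times[0,1]$. On $Q=\U'\times\R\times T$ consider the Pfaffian equation
\[d_\theta h+\Omega\big(e,F+\tfrac12\delta\rho\,d_\theta e\big)=0,\]
with a small parameter $\delta$. The pair $(e^0,h^0)$ solves it for $\delta=0$, and for all $\delta$ off the support of $\rho$. At $\delta=0$ the operator is regular, since $\Lambda(\dot e,\dot h)=\dot h$ and $L_i(\dot e,\dot h)=\Omega(\dot e,F_i)$. Lemma \ref{lemma:correction} gives solutions $(e^\delta,h^\delta)\to(e^0,h^0)$.

For small $\delta$, the maps $(e,h)=\delta\rho\,(e^\delta,h^\delta)$ are then profiles for $F$. Near $F_0$ they vanish for $\alpha=0$. For $F=F_0$, $\alpha=1$ and $\theta_k=0$ we have, uniformly,
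\[\varphi\big(W(F_0+de)\big)=\delta\,d\varphi(\eta\otimes B'')+o(\delta)=\delta(\cos t,\sin t)+o(\delta).\]
Fix $\delta>0$ so that this never vanishes. Then choose $\U$ so small that $\rho=\alpha$ on $\U\times[0,1]$ and
\begin{equation}\label{eqn:miss}
W(F+de)\notin Y\qquad\text{for }F\in\U,\ \alpha=1,\ \theta_k=0.
\end{equation}

\noindent\underline{Step 3: The bridge.} Choose a compact neighborhood $K'$ of $K$ and a small $c>0$ with $K'\times[-2c,0]\subset O$. Let $\alpha$ be a cut-off function equal to $1$ near $K'\times\{-c\}$, with compact support in $O\cap\{-2c<z<0\}$. Apply Lemma \ref{lemma:corrugation} to $v_t=S_{t\chi}u$, with $(s,t)$ as parameter and with the profiles of Step 2. Take $r$ small, and $\eps$ small with $c/\eps\in2\pi\Z$.

The resulting homotopy $w_t$ equals $v_t$ outside a compact subset of $O\cap\{-2c<z<0\}$. By the locality statement of that lemma, it is supported in $K'$. By \eqref{eqn:miss}, its differentials along $K'\times\{-c\}$ are passable. Lemma \ref{lemma:local} gives a bridge from $w_0$ to $w_1$ across the level $-c$, inside $O$. Continued by $w_1$ for $z\ge-c$, it is a bridge from $u$ to $S_\chi u$.\qed

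\subsection{Proof of Proposition \ref{prop:avoid} (2)}
Let $\G'$ be an open neighborhood of $W(F_0)$ in which $Y$ is a submanifold of codimension greater than $k$, and choose $\U$ with $W(\U)\subset\G'$. General position will avoid $Y$ for each single parameter $s$, though not for all at once. We therefore treat different parameters at different levels.\smallskip

\noindent\underline{Step 1: Infinitesimal deformations.} An \emph{infinitesimal deformation} of $u$ is a vector field $\zeta$ along $u$ with $d(\lambda\zeta)+d\lambda(\zeta,du)=0$. For any $\R^p$-valued function $\psi$ we obtain such fields by solving
\begin{equation}\label{eqn:algebraic}
\lambda\zeta=\psi,\qquad d\lambda(\zeta,du)=-d\psi,
\end{equation}
which is a linear algebraic system of full rank. In particular, they can be cut off, and extended to nearby parameters.

We claim that for each point $x$ and hyperplane $\pi\subset\R^k$, the induced variations of $W=du_x(\pi)$ fill $T_W\G$. The value $\zeta(x)$ is arbitrary, by a choice of the $1$-jet of $\psi$. A vector tangent to the fiber of $\G\to M$ is represented by a linear map $G:\pi\to\D_{u(x)}$ for which $\Omega(G\,\cdot,du_x\,\cdot)$ is symmetric. By regularity, $G$ extends to $\R^k$ with the same property. Take $\zeta_0$ with $\zeta_0(x)=0$ and $d\zeta_0(x)=G$. Take $\psi$ with zero $1$-jet and with Hessian $-\Omega(G\,\cdot,du_x\,\cdot)$ at $x$. Then the error of $\zeta_0$ in \eqref{eqn:algebraic} has zero $1$-jet at $x$. So $\zeta_0$ can be corrected without changing its $1$-jet there, which proves the claim.\smallskip

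\noindent\underline{Step 2: Perturbations.} Choose a compact neighborhood $K'$ of $K$ and a small $c>0$ with $K'\times[-c,0]\subset O$. All modifications will take place over the interior of $K'$. Let $d=\dim P$, and choose disjoint closed intervals $I_0,\dots,I_d\subset(-c,0)$ with midpoints $z_0<\dots<z_d$.

By Step 1 and compactness, there are finitely many compactly supported families $\zeta_i$ of infinitesimal deformations whose variations span $T_W\G$, for all hyperplanes at all points $(y,z_j-\tau\chi)$ with $(y,s)\in K$ and $\tau\in[0,1]$. Let $\mu=(\mu_i)$ be additional independent variables, and let $\rho(\mu)$ be a cut-off function equal to $1$ near the closed unit ball. Apply Lemma \ref{lemma:correction} to the Pfaffian operator
\[\zeta\mapsto\eps^{-1}(u+\eps\zeta)^*\lambda\qquad\text{at}\qquad\zeta=\rho(\mu)\sum\mu_i\zeta_i.\]
We obtain families of solutions $u^\mu=u+\eps\sum\mu_i\zeta_i+o(\eps)$ for $|\mu|\le1$. They are smooth in $(x,\mu)$, and the estimate holds with all derivatives.

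Let $W_j(y,s,\tau,\mu)\in\G$ be the image of $T_yH$ under the differential of $S_{\tau\chi}u^\mu$ at $(y,z_j)$. Fix $\eps>0$ so small that the following hold.
\begin{enumerate}
\item[(a)] For $(y,s)\in K$ and all $\tau,j$, the map $\mu\mapsto W_j$ is a submersion into $\G'$.
\item[(b)] Lemma \ref{lemma:interpolation} interpolates from $S_{\tau\chi}u$ to $S_{\tau\chi}u^\mu$ in the left half of each $I_j$, and back in the right half, continuously in $(s,\tau,\mu)$.
\end{enumerate}

\noindent\underline{Step 3: The bridge.} Call $\mu$ \emph{good for $s$} if $W_j(y,s,\tau,\mu)\notin Y$ for all $j$, $\tau$ and $y$ with $(y,s)\in K$. The pair $(y,\tau)$ ranges over a set of dimension $k$. So by (a) and Sard's theorem, for each $s$ almost every $\mu$ is good. A value which is good for $s$ is also good for nearby parameters.

The $d$-cube can be covered by the interiors of closed sets $P_0,\dots,P_d$, each a finite disjoint union of arbitrarily small closed sets. Hence there are such $P_j$, and continuous maps $\mu^j$ from $P$ to the unit ball, such that $\mu^j(s)$ is good for $s\in P_j$. Let $\rho_j$ be a smooth partition of unity on $P$ with $\supp\rho_j\subset P_j$. Put $\tau_{-1}=0$ and $\tau_j=\rho_0+\dots+\rho_j$. The homotopy
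\[t\mapsto S_{(\tau_{j-1}+t\rho_j)\chi}\,u^{\mu^j}\]
is supported in $K\cap(H\times P_j)$, where its differentials at the level $z_j$ are passable. Lemma \ref{lemma:local} gives a bridge for it across that level. Over $I_j$ we can therefore pass through
\[S_{\tau_{j-1}\chi}u,\qquad S_{\tau_{j-1}\chi}u^{\mu^j},\qquad S_{\tau_j\chi}u^{\mu^j},\qquad S_{\tau_j\chi}u,\]
using (b), this bridge, and (b) again. We use $u$ below $I_0$, and $S_{\tau_j\chi}u$ from $I_j$ up to the next interval, or up to $z=0$ if $j=d$. Since $\tau_d=1$, the result is a bridge from $u$ to $S_\chi u$ in $O$.\qed

\section{Non-Ample Planes of Curvature Forms}\label{sec:algebra}
Throughout this section $n>k(p+1)$. Put $D=\R^n$, $N=\R^p$ and $\A=\hom(\Lambda^2D,N)$. \emph{Invariant} will mean invariant under the general linear groups of the source and the target.

\subsection{Reduced Forms}
If $W\subset D$ is a regular isotropic $(k-1)$-plane for $\Omega\in\A$, then $\Omega$ induces an $N$-valued $2$-form $\Omega_W$ on $W^\Omega/W$. This space has dimension
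\[n'=n-(k-1)(p+1)\ge p+2.\]
Let $E=\R^{n'}$ and $\A'=\hom(\Lambda^2E,N)$. A vector $v\in E$ is \emph{singular} for $\omega\in\A'$ if $\omega(\cdot,v):E\to N$ is not onto.

\begin{lemma}\label{lemma:codimTwo}
There is an invariant algebraic set $\mathcal B\subset\A'$ of codimension at least $2$, such that for $\omega\notin\mathcal B$ the singular vectors have codimension at least $2$ in $E$. For $p=1$ one can take $\mathcal B=\{0\}$.
\end{lemma}
\begin{proof}
The kernel of a nonzero scalar $2$-form has codimension at least $2$, so let $p\ge2$. It is enough to work over $\mathbb C$. For $v\ne0$, the non-surjective maps $E/\langle v\rangle\to N$ form an irreducible variety of codimension $n'-p$. Hence
\[\mathcal I=\{(\omega,v)\mid v\ne0\text{ is singular for }\omega\}\]
is irreducible, of dimension $\dim\A'+p$. It projects onto $\A'$, because every complex pencil of $2$-forms has a degenerate member. So the generic fiber has dimension $p<n'-1$.

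Let $\mathcal B$ be the closure of the set of $\omega$ whose fiber has dimension at least $n'-1$. Its preimage is a proper closed subset of $\mathcal I$. Thus $\dim\mathcal B+n'-1\le\dim\A'+p-1$, and $\mathcal B$ has codimension at least $n'-p\ge2$.
\end{proof}

For a linear map $A:E\to\operatorname{End}N$ and $\nu\in N$, define $(A\wedge A)\nu\in\A'$ by
\[(a,a')\mapsto\big(A(a)A(a')-A(a')A(a)\big)\nu.\]

\begin{lemma}\label{lemma:rankTwo}
Let $p\ge2$, and let $\alpha,\alpha'$ be independent linear functionals on $\A'$. For $A$ outside a proper algebraic subset, the map $N\to\R^2$, $\nu\mapsto(\alpha,\alpha')\big((A\wedge A)\nu\big)$, is onto.
\end{lemma}
\begin{proof}
It suffices to find one such $A$. As decomposable tensors span $\A'=\Lambda^2E^*\otimes N$, the functionals remain independent on $\Lambda^2E^*\otimes N'$ for some $2$-plane $N'\subset N$. Extending endomorphisms by zero, we may assume $p=2$. Write $\alpha=(\alpha_1,\alpha_2)$ and $\alpha'=(\alpha_1',\alpha_2')$, with skew forms $\alpha_i,\alpha_i'$ on $E^*$. For $x,y,w\in E^*$ take
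\[A=\begin{pmatrix}w&x\\y&0\end{pmatrix},\qquad A\wedge A=\begin{pmatrix}x\wedge y&w\wedge x\\y\wedge w&y\wedge x\end{pmatrix}.\]
Suppose that the determinant of our map vanishes for all $x,y,w$. Its components of multidegrees $(2,1,1)$, $(1,2,1)$ and $(2,2,0)$ give, after renaming variables,
\begin{align}
\alpha_i(x,y)\,\alpha_i'(x,w)&=\alpha_i'(x,y)\,\alpha_i(x,w),\qquad i=1,2,\label{eqn:dep1}\\
\alpha_1(x,y)\,\alpha_2'(x,y)&=\alpha_1'(x,y)\,\alpha_2(x,y).\label{eqn:dep2}
\end{align}

Identity \eqref{eqn:dep1} makes $\alpha_i$ and $\alpha_i'$ dependent. Indeed, suppose $\alpha_i(x,y)\ne0$, and subtract a multiple of $\alpha_i$ from $\alpha_i'$ so that $\alpha_i'(x,y)=0$. Then \eqref{eqn:dep1}, with $x$ and $y$ exchanged, gives $\alpha_i'(y,\cdot)=0$. Applying it again gives $\alpha_i'(x',\cdot)=0$ for all $x'$ near $x$, so $\alpha_i'=0$.

After changing the basis of $\langle\alpha,\alpha'\rangle$ we may thus assume $\alpha_1'=0$. Then $\alpha_2'\ne0$, and \eqref{eqn:dep2} gives $\alpha_1=0$. Since $\alpha_2,\alpha_2'$ are dependent, so are $\alpha,\alpha'$. This is a contradiction.
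\end{proof}

\subsection{The Universal Non-Ample Locus}
Let $\mathbf G$ be the manifold of pairs $(\Omega,W)$, where $\Omega\in\A$ and $W$ is a hyperplane in some regular isotropic $k$-plane. As $W$ is regular, the projection $\mathbf G\to\A$ is a submersion. The spaces $\Pi_\eta$ are tangent to its fibers, and thin subsets of $\mathbf G$ are defined as before.

\begin{prop}\label{prop:universal}
There are closed invariant semialgebraic sets $\mathbf G\supset\mathbf Y_0\supset\dots\supset\mathbf Y_l=\emptyset$ such that $W$ is ample for $(\Omega,W)\notin\mathbf Y_0$, and each stratum $\mathbf Y_j\setminus\mathbf Y_{j+1}$ is of one of two kinds:
\begin{enumerate}
\item $\mathbf Y_j$ is thin at all its points;
\item it is a submanifold of codimension greater than $k$, on which the projection to $\A$ has constant rank.
\end{enumerate}
\end{prop}
\begin{proof}
Since $\Omega_W\ne0$ on $\mathbf G$, for $p=1$ we take $\mathbf Y_0=\emptyset$. Let $p\ge2$. Taking successive singular loci, filter $\mathcal B=\mathcal B_0\supset\mathcal B_1\supset\cdots$ by invariant algebraic sets whose differences are submanifolds. Put $\mathbf B_j=\{(\Omega,W)\mid\Omega_W\in\mathcal B_j\}$, which makes sense by invariance. Outside $\mathbf B_0$ the plane $W$ is ample.

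Let $\mathbf Z_j$ be the set of points of $\mathbf B_j\setminus\mathbf B_{j+1}$ at which $\mathbf B_j$ is not thin. We claim that
\begin{equation}\label{eqn:codim}
\operatorname{codim}\mathbf Z_j\ge2+(k-1)=k+1.
\end{equation}

The group $GL(D)$ acts transitively on the pairs consisting of a $(k-1)$-plane $W$ and a surjection $D/W\to\hom(W,N)$. So we may count dimensions with $W$ and $\Omega|_{D\times W}$ fixed. Write
\[D=W\oplus E\oplus(W^*\otimes N),\qquad W^\Omega=W\oplus E,\qquad\Omega(\eta\otimes\nu,w)=\eta(w)\nu\quad(w\in W).\]
The remaining components of $\Omega$ are free, apart from the open condition that $\omega=\Omega|_E$ has a non-singular vector. In particular $\mathbf B_j\setminus\mathbf B_{j+1}$ is a submanifold. Thinness at its points means that some $\Pi_\eta$ has rank at least $2$ in the normal space, which is an open semialgebraic condition. Among the free components are $\omega=\Omega_W$ and the maps
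\[A_\eta:E\to\operatorname{End}N,\qquad A_\eta(a)\nu=\Omega(\eta\otimes\nu,a),\]
for $\eta$ in a basis of $W^*$.

Fix such an $\eta$, and $w\in W$ with $\eta(w)=1$. The vector $b=\eta\otimes\nu\in D$ lies in $(\ker\eta)^\Omega$, so the curve $W_t=\ker\eta+\R(w+tb)$ is tangent to $\Pi_\eta$. For $a\in E$ put $a_t=a+t\,\eta\otimes A_\eta(a)\nu$. Then $a_t\in(\ker\eta)^\Omega$ and
\[\Omega(a_t,w+tb)=tA_\eta(a)\nu+t\,\Omega(a,b)+O(t^2)=O(t^2).\]
Thus $a\mapsto a_t$ identifies $E$ with $W_t^\Omega/W_t$ to first order, and
\[\frac{d}{dt}\Big|_{t=0}\Omega(a_t,a_t')=A_\eta(a')A_\eta(a)\nu-A_\eta(a)A_\eta(a')\nu.\]
So the derivative of the reduced form is $-(A_\eta\wedge A_\eta)\nu$. Another identification changes it by a vector tangent to the orbit of $\omega$.

Now let $\omega\in\mathcal B_j\setminus\mathcal B_{j+1}$. Choose two functions near $\omega$ which vanish on $\mathcal B_j$ and have independent differentials $\alpha,\alpha'$ at $\omega$. These differentials annihilate the tangent space of the orbit. By Lemma \ref{lemma:rankTwo}, the set $\mathbf B_j$ is thin at $(\Omega,W)$ unless each of the $k-1$ independent components $A_\eta$ lies in a proper algebraic subset determined by $\omega$. As $\mathcal B_j$ has codimension at least $2$, this proves \eqref{eqn:codim}.

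Consider the chain of closed sets $\mathbf B_0\supset\mathbf Z_0\cup\mathbf B_1\supset\mathbf B_1\supset\mathbf Z_1\cup\mathbf B_2\supset\cdots$. Refine it by repeatedly removing from each $\mathbf Z_j$ the open set where it is a manifold of top dimension and the projection to $\A$ has maximal rank. This process is invariant and terminates, and it yields the required chain.
\end{proof}

\section{$h$-Principle and Existence of Horizontal Immersions}\label{sec:main}

\subsection{Horizontal Immersions into Generic Distributions}
Let $n>k(p+1)$. In a chart $U\subset M$, the curvature of $\D$ is a map $\Omega:U\to\A$.

\begin{defn}
The distribution $\D$ is \emph{$k$-generic} if, in every chart, $\Omega:U\to\A$ is transverse to the projection $\mathbf Y_j\setminus\mathbf Y_{j+1}\to\A$ of each stratum of the second kind.
\end{defn}

As the strata are invariant, the condition does not depend on the trivializations.

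\begin{theorem}\label{thm:generic}
Let $n>k(p+1)$.
\begin{enumerate}
\item If $\D$ is $k$-generic, then $\relHor$ satisfies the complete $h$-principle over every $k$-manifold.
\item The $k$-generic distributions are residual in the Whitney $C^\infty$-topology.
\item There is a nonempty invariant Zariski open set $\A_0\subset\A$ such that $\D$ is $k$-generic whenever its curvature lies in $\A_0$ at every point. Moreover, each form in $\A_0$ has a regular isotropic $k$-plane.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Over a chart we have $\G=U\times_\A\mathbf G$. By invariance, the preimages of the $\mathbf Y_j$ patch together to closed sets $Y_j\subset\G$. Thinness passes to preimages, because the spaces $\Pi_\eta$ are tangent to the fibers. By $k$-genericity, $\G\to\mathbf G$ is transverse to the strata of the second kind, so their preimages are submanifolds of codimension greater than $k$. Hence $Y_0$ is negligible, and Theorem \ref{thm:criterion} applies.

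(2) Locally, a distribution is the graph of a $\hom(\R^n,\R^p)$-valued function. Its curvature is the skew part of the derivative along the graph, and so is a submersive function of the $1$-jet. By the constant rank condition, $k$-genericity amounts to transversality of $\Omega$ to countably many submanifolds of $\A$. The claim follows from Thom's jet transversality theorem.

(3) Consider the strata of the second kind on which the projection is not a submersion. Their images form an invariant semialgebraic set of positive codimension. Outside its Zariski closure, transversality is automatic.

For the last assertion, take coordinates $x_i,q_{ai}$ ($1\le i\le k$, $1\le a\le p$), together with $n-k(p+1)$ further ones, on $\R^n$. Let
\begin{equation}\label{eqn:model}
\Omega_0=(\omega^1,\dots,\omega^p),\qquad\omega^a=\sum_idx_i\wedge dq_{ai}.
\end{equation}
The vectors $e_i=\partial_{x_i}$ span a regular isotropic $k$-plane. Choose complements $L_j$ of $\langle e_1,\dots,e_{j-1}\rangle^{\Omega_0}$. The linear conditions $v_j\in e_j+L_j$ and $\Omega(v_i,v_j)=0$ for $i<j$ determine $v_1,\dots,v_k$ successively as rational functions of $\Omega$. They are defined, and form a regular frame, on a Zariski neighborhood of $\Omega_0$. Intersect the union of the translates of this neighborhood with the open set found above.
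\end{proof}

\subsubsection{Existence of Closed Horizontal Submanifolds}
\begin{corr}\label{corr:existence}
Let $n>k(p+1)$, and suppose that the curvature at $m\in M$ lies in $\A_0$. Then every closed parallelizable $k$-manifold has a regular horizontal embedding into any neighborhood of $m$.
\end{corr}
\begin{proof}
Restrict to a small chart about $m$ on which the curvature stays in $\A_0$. A framing of $\Sigma$ and a regular isotropic frame at $m$ define a section of $\relHor$ over the constant map. Theorem \ref{thm:generic} gives a solution $u$.

There is a neighborhood of the diagonal in $\Sigma\times\Sigma$ containing no double point of any map $C^1$-close to $u$. Construct perturbations $u^\mu$ as in the proof of Proposition \ref{prop:avoid} (2), using the framing in place of coordinate fields. Infinitesimal deformations take arbitrary values at two distinct points. So we can arrange that $\mu\mapsto u^\mu(x)-u^\mu(x')$ is a submersion for all $(x,x')$ outside that neighborhood. Since $\dim M>2k$, almost every $u^\mu$ is an embedding.
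\end{proof}

Theorems \ref{thmA} and \ref{thmB} follow from Theorem \ref{thm:generic} and Corollary \ref{corr:existence}.

\subsection{Failure of the $h$-Principle}
For $\Omega\in\A$ let $M_\Omega=\R^n\times\R^p$, with coordinates $(\xi,h)$ and the distribution $\ker\big(dh+\frac12\Omega(\xi,d\xi)\big)$. The projection to $\R^n$ identifies its curvature with $\Omega$. If $\Omega$ is onto, this is a Carnot group of step $2$.

\begin{theorem}\label{thm:counter}
No closed $k$-manifold admits a regular horizontal immersion into $M_\Omega$ in either of the following cases:
\begin{enumerate}
\item $p=2$, $n=3k$, and $\Omega$ is arbitrary;
\item $p\ge2$, $n\ge k(p+1)$, and $\Omega$ is the form \eqref{eqn:model}.
\end{enumerate}
On the other hand, $\relHor$ has a section over the $k$-torus in case (2), and in case (1) for all $\Omega$ in a nonempty Zariski open set.
\end{theorem}
\begin{proof}
(1) Write $\Omega=(\omega^1,\omega^2)$, and define a constant $k$-form $\phi$ on $\R^{3k}$ by
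\[\phi(v_1,\dots,v_k)\,\mathrm{vol}=(\omega^1)^k\wedge\iota_{v_1}\cdots\iota_{v_k}(\omega^2)^k.\]
If the frame $(v_i)$ is isotropic, then $\iota_{v_1}\cdots\iota_{v_k}(\omega^a)^k=\pm k!\bigwedge_i\iota_{v_i}\omega^a$, and this form is annihilated by each $\iota_{v_j}$. Contracting the defining identity with the frame gives
\[\phi(v_1,\dots,v_k)\,\iota_{v_1}\cdots\iota_{v_k}\mathrm{vol}=\pm(k!)^2\bigwedge_i\iota_{v_i}\omega^1\wedge\bigwedge_i\iota_{v_i}\omega^2.\]
So $\phi$ does not vanish on regular isotropic frames. If $(\xi,h):\Sigma\to M_\Omega$ is a solution, then $\xi^*\phi$ is an exact volume form on $\Sigma$. By Stokes' theorem, $\Sigma$ is not closed.

(2) The forms $\omega^1,\omega^2$ are pulled back from $\R^{3k}$ by a linear projection. A regular isotropic frame for $\Omega$ projects to one for $(\omega^1,\omega^2)$, so the same argument applies.

Finally, any regular isotropic $k$-plane gives a section over the torus. Such planes exist by the construction following \eqref{eqn:model}, which only needs $n\ge k(p+1)$.
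\end{proof}

This proves Theorem \ref{thmC}.

\begin{remark}
The obstruction uses that $\phi$ is closed, a property which need not survive a perturbation of the distribution. We do not know whether Theorem \ref{thmA}, in contrast to Theorem \ref{thmB}, extends to $n=k(p+1)$.
\end{remark}

\subsection{Horizontal Immersions into Fat Distributions}
Recall that $\D$ is \emph{fat} if $\ell\circ\Omega$ is nondegenerate for every nonzero $\ell\in(T_mM/\D_m)^*$ and every $m$. It is a \emph{quaternionic contact structure} if $p=3$ and locally $\Omega=(g(J_a\,\cdot,\cdot))_{a=1,2,3}$, for a metric $g$ and a quaternionic structure $(J_a)$ on $\D$. In the latter case all isotropic subspaces are regular \cite{Pan}, so every horizontal immersion is a solution.

\begin{theorem}\label{thm:fat}
The relation $\relHor$ satisfies the complete $h$-principle over every $k$-manifold in each of the following cases:
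\begin{enumerate}
\item every isotropic $k$-plane is regular, as for quaternionic contact structures;
\item $\D$ is fat and $n>(2k-1)p$.
\end{enumerate}
\end{theorem}
\begin{proof}
We show that for each $W\in\G$ the non-regular vectors have codimension at least $2$ in $W^\Omega$. Then Theorem \ref{thm:criterion} applies with the empty negligible set.

In case (1) the non-regular vectors are those of $W$. As a regular vector exists, $\dim W^\Omega/W\ge p+1\ge2$.

In case (2), the subspace $W^\Omega$ has codimension $(k-1)p$. So each $\ell\circ\Omega|_{W^\Omega}$ has rank at least $n-2(k-1)p\ge p+1$. The non-regular vectors are the union of the kernels of these forms, as $\ell$ runs over a projective space of dimension $p-1$. This union has codimension at least $2$.
\end{proof}

This proves Theorem \ref{thmD}. For a quaternionic contact structure, the space of isotropic $k$-frames is $(n-4k+2)$-connected when $n\ge4k$ \cite[\S5.3]{BD}. Obstruction theory then gives a section of $\relHor$ over any given map if also $n\ge5k-3$, and we obtain the following.

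\begin{corr}
Let $\D$ be a quaternionic contact structure with $\rk\D\ge\max\{4\dim\Sigma,\,5\dim\Sigma-3\}$. Then every continuous map $\Sigma\to M$ can be $C^0$-approximated by horizontal immersions. In particular, this holds for all surfaces when $\dim M=11$ and for all $3$-manifolds when $\dim M=15$.
\end{corr}

\end{document}
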